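\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Entropy on High-Dimensional Polytopes]{Entropy of Convex Functions and Convex Sets on High-Dimensional Polytopes}
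\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 41A46, 52A41; Secondary 52A23, 52B11, 62G08}
\keywords{metric entropy, convex functions, convex sets, polytopes, curse of dimensionality, stochastic localization}

\begin{abstract}
Let $\Omega$ be a convex body in $\R^d$ with its uniform probability measure. We study the growth in $d$, at a fixed small accuracy, of the metric entropy of the convex subsets of $\Omega$, and of the $L^p$-entropy of the convex functions on $\Omega$ with $L^r$-norm at most $1$, $1\le p<r<\infty$. For every polytope with at most $\exp(d^{o(1)})$ facets, both entropies are $\exp(d^{1/2+o(1)})$. No convex body has a smaller exponent, and for the Euclidean ball both entropies are at least $e^{cd}$. For bounded convex functions on the same polytopes the entropy is $\exp(d^{o(1)})$. It follows that an arbitrary convex subset of such a polytope can be estimated from $\exp(d^{1/2+o(1)})$ labelled uniform points, and that this exponent is optimal. The upper bounds come from an induction on the dimension that alternates Poisson and Gaussian localization.
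\end{abstract}

\maketitle

\section{Introduction}

For a class $\cF$ in a normed space, let $N(\eps,\cF,\|\cdot\|)$ be the least number of closed balls of radius $\eps$ whose union contains $\cF$. Its logarithm $H(\eps,\cF,\|\cdot\|)$ is the metric entropy of $\cF$ \cite{KT}. In statistics, this quantity governs how many observations are needed to estimate an unknown member of $\cF$ with accuracy $\eps$; see \cite{Birge,YB}.

This paper is about the dependence of entropy on the dimension under convexity constraints. Let $\Omega\subset\R^d$, $d\ge2$, be a convex body and let $\mu$ be the uniform probability measure on $\Omega$. All norms $\|\cdot\|_p$ are taken with respect to $\mu$. We write $\cC_r(\Omega)$ for the class of convex functions on $\Omega$ with $\|f\|_r\le1$, and $\cS(\Omega)$ for the class of indicators of convex subsets of $\Omega$.

We begin with what is known. For fixed $d$ and $\eps\to0$, Bronshtein \cite{Bron} found the orders $\eps^{-(d-1)/2}$ for convex sets and $\eps^{-d/2}$ for bounded, uniformly Lipschitz convex functions. On the cube, the order $\eps^{-d/2}$ was established for $\cC_\infty$ by Guntuboyina and Sen \cite{GS}, and for $\cC_r$ by Guntuboyina \cite{Gun}. Gao and Wellner \cite{GW} discovered that the shape of the domain matters. The order $\eps^{-d/2}$ is a lower bound for every $\Omega$ and is attained by polytopes, whereas for large $p$ the ball has much greater entropy. All these upper bounds are at least exponential in $d$ when $\eps$ is fixed. So they leave open whether estimation under convexity really needs exponentially many observations.

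For the Gaussian measure it does not. Klivans, O'Donnell and Servedio \cite{KOS} proved that $\exp(d^{1/2+o(1)})$ labelled points are necessary and sufficient for learning a convex set. Their upper bound uses Hermite expansions and Ball's bound on Gaussian surface area \cite{Ball}. For general product measures, the bounds of Harms and Yoshida \cite{HY} are at least exponential in $d$. On the discrete cube $\{-1,0,1\}^d$, Black, Blais and Harms \cite{BBH} placed the exponent between $1/2$ and $3/4$. Hinrichs, Novak and Wo\'zniakowski \cite{HNW} showed that deterministic recovery of a bounded convex function on $[0,1]^d$ takes exponentially many function values, and they expected the same for arbitrary linear functionals. A general polytope has no product structure, no symmetry and no explicit orthogonal expansion, and we know of no subexponential bound for it in the literature.

We now state our results. For a polytope in $\R^d$ with $m$ facets and $0<\eps<1$, put
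$$
K(\eps)=\lambda\exp\sqrt{\log d\cdot\log\lambda},\qquad \lambda=\log(3m/\eps).
$$
If $\eps$ is fixed and $\log m=d^{o(1)}$, then $K(\eps)=d^{o(1)}$. This includes all polytopes with polynomially many facets.

\begin{theorem}\label{thm1}
Let $\Omega$ be a convex body in $\R^d$, and let $1\le p<r<\infty$.

(i) There is an absolute constant $c>0$ such that for $d\ge1/c$,
$$
H(c,\cS(\Omega),\|\cdot\|_1)\ge e^{c\sqrt d},\qquad H(c/r,\cC_r(\Omega),\|\cdot\|_p)\ge e^{c\sqrt d}.
$$

(ii) If $\Omega$ is a polytope with $m$ facets, then for all $0<\eps<1$,
\begin{align*}
H(\eps,\cS(\Omega),\|\cdot\|_1)&\le\exp\bigl(K(\eps)^{C}\,\eps^{-2}\sqrt d\,\bigr),\\
H(\eps,\cC_r(\Omega),\|\cdot\|_p)&\le\exp\bigl(K(\eps)^{C'}\eps^{-\alpha}\sqrt d\,\bigr).
\end{align*}
Here $\alpha=\max(2,p)\,r/(r-p)$, the constant $C$ is absolute, and $C'$ depends only on $p$ and $r$.
\end{theorem}

Thus, at any fixed small accuracy, both entropies equal $\exp(d^{1/2+o(1)})$ whenever $\log m=d^{o(1)}$. Nothing is assumed about the angles or the combinatorial type of the polytope. Some bound on $m$ is needed, because polytopes approximate the ball, and the ball behaves differently.

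\begin{theorem}\label{thm2}
If $\Omega$ is a Euclidean ball, then Theorem~\ref{thm1} (i) holds with $e^{cd}$ in place of $e^{c\sqrt d}$.
\end{theorem}

So the contrast between polytopes and the ball found in \cite{GW} reappears in high dimension, where it decides whether there is a curse of dimensionality. For bounded functions on a polytope even the factor $\sqrt d$ disappears.

\begin{theorem}\label{thm3}
If $\Omega$ is a polytope with $m$ facets, $1\le p<\infty$ and $0<\eps<1$, then
$$
H(\eps,\cC_\infty(\Omega),\|\cdot\|_p)\le\exp\bigl(K(\eps)^{C'}\eps^{-\max(2,p)}\bigr),
$$
where $C'$ depends only on $p$.
\end{theorem}

All the upper bounds are deduced from a statement on linear approximation.

\begin{theorem}\label{thm4}
There is an absolute constant $C$ with the following property. Let $\Omega$ be a polytope with $m$ facets, and let $0<\delta<1$.

(i) For each $A\ge1$ there is a subspace $\cV\subset L^2(\mu)$ with
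$$\log\dim\cV\le K(\delta)^CA\,\delta^{-2}\sqrt d$$
such that $\min(f,1)$ is within $\delta$ of $\cV$ for every convex $f\ge0$ with $\|f\|_1\le A$.

(ii) There is a subspace $\cV\subset L^2(\mu)$ with $\log\dim\cV\le K(\delta)^C\delta^{-2}$ such that every convex $f:\Omega\to[0,1]$ is within $\delta$ of $\cV$.
\end{theorem}

\begin{corollary}\label{cor}
Fix a sufficiently small $\eps>0$. Let $\Omega\subset\R^d$ be a known polytope with $\log m=d^{o(1)}$, and let the design points be independent with law $\mu$.

(i) The least number of points, labelled by membership, from which every convex $S\subset\Omega$ can be estimated with $\E\mu(\hat S\triangle S)\le\eps$ is $\exp(d^{1/2+o(1)})$.

(ii) In regression with independent centered errors of variance at most $1$, every $f\in\cC_\infty(\Omega)$ can be estimated with $\E\|\hat f-f\|_2^2\le\eps$ from $\exp(d^{o(1)})$ observations.
\end{corollary}

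Here is the plan of the proof of Theorem~\ref{thm4}. If a class has no good approximating subspace, then some Gram matrix of its members has large von Neumann entropy. We reveal a random point $X\in\Omega$ gradually, by Eldan's stochastic localization \cite{Eldan,LV}, and bound the speed at which this entropy is lost. Convexity gives such a bound as long as $X$ is not close to a facet, but in high dimension $X$ is typically close to many facets. We therefore locate these facets by Poisson observations. Few of the observations are non-zero, so their effect is essentially of low rank, and low-rank terms lead to the same problem in a smaller dimension.

The general view of localization by arbitrary observations follows Chen and Eldan \cite{CE}. Localization with a frozen barycenter appears in \cite{Ktube,EKZ} and goes back to the needle decompositions of \cite{LS}. We also use the Stein kernels of Fathi \cite{Fathi}, which rest on work of Klartag \cite{Kmoment}, and a symmetrization argument of Huang and Tropp \cite{HT}. The lower bounds are adaptations of Nazarov's random polytopes \cite{Naz}, as in \cite{KOS}. Related lower bounds for learning a body from interior points are in \cite{GR,KDR}.

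\begin{remark}
We do not know whether $K(\eps)$ can be replaced by $\lambda$, and we do not claim that the powers of $\eps$ are optimal. For fixed $d$ and $\eps\to0$ the bounds of \cite{GW} are better. Corollary~\ref{cor} concerns sample size only, not computation.
\end{remark}

\section{Proofs}

The letters $C,c$ denote positive absolute constants that may change from line to line. Inequalities between symmetric matrices refer to the positive semidefinite order, and $\|U\|$ is the operator norm of a matrix $U$. For a random vector we write $\Var\Phi=\E|\Phi-\E\Phi|^2$. We shall use the classical fact \cite{KPB} that a non-negative log-concave random variable $\xi$ with mean $1$ satisfies
\begin{equation}\label{moments}
\E\xi^a\le\Gamma(a+1)\le a^a\quad(a\ge1),\qquad\text{and hence}\qquad \E e^{\xi/2}\le2.
\end{equation}
Through Subsection~\ref{sec:linear}, $\Omega$ is a polytope with $m$ facets and $\delta\in(0,1)$ is fixed.

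\subsection{Scaling and Smoothing}
This subsection fixes a position for $\Omega$ and replaces the functions in Theorem~\ref{thm4} by smooth ones.

Our statements are invariant under affine maps. By John's theorem we may assume that $\frac1{2d}\B\subset\Omega\subset\frac12\B$, where $\B$ is the Euclidean unit ball. Put
$$
n=C_0(m/\delta)^2,\qquad L=\log n,
$$
where $C_0\ge256$ is a sufficiently large absolute constant. Then $d<m\le n$, and we use freely inequalities that hold for all large $n$. Let $s_1,\dots,s_m$ be the affine functions that give, on $\Omega$, the distances to the hyperplanes of the facets. They take values in $[0,1]$ on $\Omega$. The set $\partial^*=\{x\in\Omega:\min_is_i(x)<n^{-3}\}$ is disjoint from $(1-2dn^{-3})\Omega$, so
\begin{equation}\label{layer}
\mu(\partial^*)\le2d^2n^{-3}\le2/n.
\end{equation}

\begin{lemma}[Smoothing]\label{smoothing}
For every convex $f\ge0$ on $\Omega$ there are smooth functions $g:\R^d\to[0,1]$ and $\psi:\R^d\to[0,\infty)$ such that $\|g-\min(f,1)\|_2\le\delta/2$, $\psi\le f+1$ on $\Omega$, and
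$$
|\nabla g|\le n,\qquad|\nabla\psi|\le n,\qquad\nabla^2\psi\ge\nabla g\,\nabla g^T.
$$
\end{lemma}

\begin{proof}
The function $f_1(x)=\inf_{y\in\Omega}(f(y)+n|x-y|)$ is non-negative, convex and $n$-Lipschitz on $\R^d$, and $f_1\le f$ on $\Omega$. Moreover $\{f_1<u\}\subset\{f<u\}+n^{-1}\B$. By Steiner's formula and the monotonicity of intrinsic volumes, adding $n^{-1}\B$ increases the volume of a convex subset of $\Omega$ by no more than it increases that of $\Omega$. Hence
$$\mu(f_1<u\le f)\le(1+2d/n)^d-1\le4d^2/n.$$
Integration over $0<u<1$ gives $\|\min(f,1)-\min(f_1,1)\|_2\le2d/\sqrt n\le\delta/8$.

Let $f_2$ be a mollification of $f_1$ with $|f_2-f_1|\le\delta/8$. Choose a smooth $\chi$ with $0\le\chi\le1$, $0\le\chi'\le1$ and $|\chi(u)-\min(u,1)|\le\delta/8$ for $u\ge0$. Take $g=\chi(f_2)$ and $\psi=\int_0^{f_2}\chi$. The Hessian inequality holds because $f_2$ is convex and $\chi'\ge(\chi')^2$.
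\end{proof}

Given $M$ such pairs $(g_a,\psi_a)$, set $G=M^{-1/2}(g_1,\dots,g_M)$ and $\Psi=M^{-1}\sum_a\psi_a$. Then $\Psi\ge0$ and
\begin{equation}\label{GPsi}
|G|\le1,\qquad\|DG\|_\HS\le n,\qquad|\nabla\Psi|\le n,\qquad\nabla^2\Psi\ge DG^TDG.
\end{equation}
We keep $G$ and $\Psi$ fixed from now on. No constant will depend on $M$.

\subsection{Admissible Measures}
Next we describe a class of measures that is stable under all the conditionings to be used. Let $\cL$ be the family of affine functions
$$
2^js_i,\qquad1\le i\le m,\quad0\le j\le\lceil3\log_2n\rceil.
$$
It has at most $n^2$ members.

\begin{definition}
Let $k,t\ge0$ be real numbers. A probability measure $\nu$ is {\sl $(k,t)$-admissible} if there is an affine subspace $E$ of dimension at most $k$, meeting the interior of $\Omega$, such that $\nu$ has density proportional to $e^{-V}$ on $\Omega\cap E$, with
$$
V=Q+\sum_{\ell\in\cL}c_\ell e^{-\ell}.
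$$
Here $Q$ is a polynomial of degree at most $2$ on $E$ with $\nabla^2Q\ge tI$, and $c_\ell\ge n^{-2}$. The coefficients $c_\ell$ are regarded as part of the data of $\nu$.
\end{definition}

Derivatives of $V$ are taken along $E$. For $t>0$, the Brascamp--Lieb inequality \cite{BL} states that $\Var_\nu h\le\E_\nu\nabla h^T(\nabla^2V)^{-1}\nabla h$ for every smooth $h$.

\begin{lemma}\label{basic}
Let $\nu$ be $(k,t)$-admissible with $t>0$, let $X\sim\nu$, and let $b=\E X$.

(a) $\Cov X\le I/t$, $\ \Var G(X)\le n^2/t$, and $\log\E e^{\xi\cdot(X-b)}\le|\xi|^2/(2t)$ for all $\xi$.

(b) $\E(X-b)\cdot\nabla V(X)\le k$ and $V(b)\le\min_{\Omega\cap E}V+k$.

\noindent Suppose further that $c_\ell\ge\theta>0$ for all $\ell$ in a set $\cA\subset\cL$, and put $y_\ell=\theta e^{-\ell(X)}$ for $\ell\in\cA$.

(c) For smooth $F$ on $(0,\infty)^\cA$, we have $\Var F(y)\le\E\sum_\ell y_\ell(\partial_\ell F(y))^2$.

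(d) Let $w_\ell\in\R^a$ satisfy $|w_\ell|^2\le\sigma$, and let $B=\sum_\ell y_\ell w_\ell w_\ell^T$. For odd $q\ge3$,
$$
\E\Tr B^{2q}\le a\,\bigl(2\|\E B\|+2q^2\sigma\bigr)^{2q}.
$$
\end{lemma}

\begin{proof}
The first two claims in (a) follow from the Brascamp--Lieb inequality. Exponential tilts of $\nu$ are again $(k,t)$-admissible, so the logarithmic Laplace transform has Hessian at most $I/t$. This gives the third claim.

For $x_0\in\Omega\cap E$, the field $(x-x_0)e^{-V}$ has non-negative outward flux through the boundary of $\Omega\cap E$. Hence $\E(X-x_0)\cdot\nabla V(X)\le k$. By convexity, $V(b)\le\E V(X)\le V(x_0)+k$. This proves (b).

For (c), note that $v^T\nabla^2Vv\ge\sum_\ell y_\ell(v\cdot\nabla\ell)^2$, while the derivative of $F(y)$ in the direction $v$ is $-\sum_\ell y_\ell\,\partial_\ell F\,(v\cdot\nabla\ell)$. Apply the Cauchy--Schwarz and Brascamp--Lieb inequalities.

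For (d) we symmetrize as in \cite{HT}. Let $\Delta=B-\tilde B$, where $\tilde B$ is an independent copy of $B$. Then $\E\Delta^q=0$. Computing in an eigenbasis of $\Delta$, we see that for every symmetric $U$,
$$
\Bigl\|\sum_{i=0}^{q-1}\Delta^iU\Delta^{q-1-i}\Bigr\|_\HS^2\le q^2\Tr(U^2\Delta^{2q-2}).
$$
Apply (c) to the entries of $\Delta^q$ in each of the two independent variables, and use this bound with $U=w_\ell w_\ell^T$. We get
$$
\E\Tr\Delta^{2q}\le2q^2\sigma\,\E\Tr(B\Delta^{2q-2}).
$$
The norms $[U]_j=(a^{-1}\E\Tr|U|^j)^{1/j}$ increase with $j$, so H\"older's inequality gives $[\Delta]_{2q}^2\le2q^2\sigma[B]_{2q}$. By Jensen's inequality,
$$
[B]_{2q}\le\|\E B\|+[\Delta]_{2q}\le\|\E B\|+q^2\sigma+\tfrac12[B]_{2q},
$$
and (d) follows.
\end{proof}

\subsection{A Seminorm}
We now introduce the quantity on which the induction runs. For a probability measure $\nu$ on $\Omega$ and a bounded map $\Phi:\Omega\to\R^d$, define
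$$
\cN_\nu(\Phi)=\sup\Bigl\{\sum_{j=1}^d\Cov_\nu(\Phi_j,G^TO_jG)\ :\ \sum_{j=1}^d\E_\nu|O_jG|^2\le1\Bigr\},
$$
where $O_1,\dots,O_d$ range over the symmetric $M\times M$ matrices. This is a seminorm in $\Phi$. We write $\cN_\nu(x)$ and $\cN_\nu(Ux)$ for its values at the identity map and at a linear map $U$. In Subsection~\ref{sec:linear} we shall see that $\cN_\nu(x)^2$ controls the loss of von Neumann entropy.

An {\sl observation} of $X\sim\nu$ is a random element $W$ defined jointly with $X$. We denote by $\nu_W$ the conditional law of $X$ given $W$.

\begin{lemma}\label{seminorm}
(a) $\cN_\nu(\Phi)^2\le\Var_\nu\Phi$, and $\cN_\nu(U\Phi)\le\|U\|\cN_\nu(\Phi)$ for every $d\times d$ matrix $U$.

(b) For an observation $W$, put $\Phi^W(x)=\E[\,\E(\Phi(X)\mid W)\mid X=x]$. Then
$$
\cN_\nu(\Phi)\le\bigl(\E\cN_{\nu_W}(\Phi)^2\bigr)^{1/2}+\cN_\nu(\Phi^W).
$$

(c) Let $\nu$ be $(k,t)$-admissible with $t>0$, and let $\Phi$ take values in $\Omega$. For $s\ge t$ let $\nu_s$ be the law of $X$ given $(s-t)X+\beta_{s-t}$, where $\beta$ is an independent Brownian motion in $\R^d$. Then $\nu_s$ is $(k,s)$-admissible with the same $c_\ell$, and
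$$
\sqrt t\,\cN_\nu(\Phi)\le2+\int_t^{n^2t}\bigl(s\,\E\cN_{\nu_s}(U_sx)^2\bigr)^{1/2}\frac{ds}s,\qquad U_s=\sqrt{ts}\,\Cov_{\nu_s}(\Phi,X).
$$
\end{lemma}

\begin{proof}
Let $(O_j)$ satisfy the constraint for $\nu$, and put $u_j=G^TO_jG$. Then $|u_j|\le|O_jG|$, which gives the first claim in (a). For the second, replace $O_i$ by $\sum_jU_{ji}O_j$.

For (b), write $\Cov_\nu(\Phi_j,u_j)=\E\Cov_{\nu_W}(\Phi_j,u_j)+\Cov_\nu(\Phi_j^W,u_j)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\E\sum_j\Cov_{\nu_W}(\Phi_j,u_j)\le\E\Bigl[\cN_{\nu_W}(\Phi)\Bigl(\sum_j\E_{\nu_W}|O_jG|^2\Bigr)^{1/2}\Bigr]\le\bigl(\E\cN_{\nu_W}(\Phi)^2\bigr)^{1/2}.
\end{equation}
This inequality remains true if $\Phi$ depends on $W$.

In (c), admissibility follows from Bayes' formula. For bounded $h$, the martingale $\E_{\nu_s}h$ has differential $\Cov_{\nu_s}(h,X)\cdot d\tilde\beta_s$, where $\tilde\beta$ is the innovation Brownian motion. So, with $T=n^2t$, It\^o's isometry gives
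$$
\sqrt t\,\Cov_\nu(\Phi_j,u_j)=\int_t^T\sqrt s\,\E\Cov_{\nu_s}((U_sX)_j,u_j)\frac{ds}s+\sqrt t\,\E\Cov_{\nu_T}(\Phi_j,u_j).
$$
Sum over $j$ and apply \eqref{CS}. It remains to check that $\sqrt t\,\cN_{\nu_T}(\Phi)\le2$. Let $(O_j)$ now satisfy the constraint for $\nu_T$, and let primes refer to an independent copy under $\nu_T$. We have $u_j-u_j'=(G-G')^TO_j(G+G')$ and $|\Phi-\Phi'|\le1$. Therefore
$$
\sum_j\Cov_{\nu_T}(\Phi_j,u_j)=\tfrac12\E(\Phi-\Phi')\cdot(u-u')\le(2\Var_{\nu_T}G)^{1/2}\le\sqrt{2/t},
$$
by Lemma~\ref{basic} (a).
\end{proof}

For admissible $\nu$ define the weight
$$
\omega(\nu)=1+\min\Bigl(\sqrt d\,\E_\nu\Psi,\ \sup_\Omega\Psi\Bigr)+n\,\nu(\partial^*)+n^{-2}\max_\ell c_\ell.
$$
The first three terms are concave in $\nu$. Hence $\E\omega(\nu_W)\le\omega(\nu)$ for any observation that leaves the $c_\ell$ unchanged. Let $\kappa(k)$ be the least constant such that
\begin{equation}\label{kappa}
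\sqrt t\,\cN_\nu(x)\le\kappa(k)\sqrt{\omega(\nu)}
\end{equation}
for all $t>0$ and all $(k,t)$-admissible $\nu$. The function $\kappa$ is non-decreasing and vanishes for $k<1$. Lemmas~\ref{basic} (a) and~\ref{seminorm} (a) give $t\cN_\nu(x)^2\le k$, so $\kappa(k)\le\sqrt k$. The next four subsections improve this to $\kappa(d)\le K(\delta)^C$.

\subsection{Away from the Facets}
Here we use the convexity assumption $\nabla^2\Psi\ge DG^TDG$. It bounds $\cN_\nu(x)$, provided that most points are not much closer to any facet than the barycenter is.

\begin{lemma}\label{away}
Let $\nu$ be $(d,t)$-admissible with $t>0$ and barycenter $b$. For $1\le\rho\le n^2$ put $\Omega_\rho=\{x\in\Omega:s_i(b)\le\rho s_i(x)\text{ for all }i\}$. Then
$$
t\,\cN_\nu(x)^2\le C\rho L^2\omega(\nu)+4n\,\nu(\Omega\setminus\Omega_\rho).
$$
\end{lemma}

\begin{proof}
Let $k=\dim E$. We may assume that $k\ge1$. We may also assume that $\max c_\ell\le n^3$, since otherwise $t\cN_\nu(x)^2\le n\le\omega(\nu)$.

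By \cite[Corollary 2.4]{Fathi}, a probability density $e^{-V}$ on $\R^k$ with $\nabla^2V\ge tI$ has a symmetric Stein kernel $\tau(x)$ with $0\le\tau\le I/t$. This means that
\begin{equation}\label{stein}
\E[(X-\E X)h(X)]=\E[\tau(X)\nabla h(X)]
\end{equation}
for smooth compactly supported $h$. The same holds for $\nu$: add $\sum_ie^{-js_i}$ to $V$ on all of $E$, let $j\to\infty$, and take a weak-$*$ limit point of the kernels. By \eqref{stein},
$$
\sum_j\Cov(X_j,G^TO_jG)=2\E\sum_j\langle DG\,\tau e_j,O_jG\rangle.
$$
Using $t\tau^2\le\tau$, then \eqref{GPsi}, and then \eqref{stein} again, we obtain
\begin{equation}\label{radial}
t\,\cN_\nu(x)^2\le4t\,\E\|DG\,\tau\|_\HS^2\le4\E\Tr(\tau\nabla^2\Psi)=4\E(X-b)\cdot\nabla\Psi(X).
\end{equation}
The last integrand is at most $n$ everywhere. Write $x_u=x+u(x-b)$. If $x\in\Omega_\rho$ and $0<u\le1/\rho$, then $x_u\in\Omega$, and convexity gives
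\begin{equation}\label{dilate}
(x-b)\cdot\nabla\Psi(x)\le\Psi(x_u)/u.
\end{equation}
The choice $u=1/\rho$ proves the lemma when the minimum in $\omega(\nu)$ equals $\sup\Psi$.

In the other case we show that a dilation by about $k^{-1/2}$ changes $\nu$ by a bounded factor. Fix $x\in\Omega_\rho\cap E$, and put $\varphi(u)=V(x_u)$ and $\rho'=40L\rho$. We claim that
\begin{equation}\label{ode}
\varphi''(u)\le e\rho'\bigl(\varphi'(u)-\varphi'(-\tfrac12)\bigr)+1\qquad(|u|\le1/\rho').
\end{equation}
Consider the convex summands of $V$ one at a time. We have $|\ell(x)-\ell(b)|\le\rho\ell(x)$. If $\ell(x)\le40L$, then the second derivative of $u\mapsto c_\ell e^{-\ell(x_u)}$ varies by a factor of at most $e$ on $[u-1/\rho',u]\subset[-\frac12,u]$. So this summand satisfies \eqref{ode} without the last term, and so does $Q$. If $\ell(x)>40L$, then its second derivative is at most $n^3\rho^2\ell(x)^2e^{-\ell(x)/2}\le n^{-2}$. Summing proves \eqref{ode}.

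By Lemma~\ref{basic} (b), $\varphi'(-\frac12)\ge2(\varphi(-\frac12)-V(b))\ge-2k$. Thus $w=\varphi'+2k+1$ is positive and satisfies $w'\le e\rho'w$ for $|u|\le1/\rho'$.

Let $u_1=1/(\rho'\sqrt k)$. A change of variables gives $\E e^{V(X)-V(X_{-u_1})}\le(1-u_1)^{-k}$. By Markov's inequality, all $x$ outside a set of $\nu$-measure $1/n$ satisfy
$$
\varphi'(-u_1)\le\frac{\varphi(0)-\varphi(-u_1)}{u_1}\le\frac{L-k\log(1-u_1)}{u_1}\le k+\frac{2L}{u_1}.
$$
Let $\Omega'$ be the set of such $x$ in $\Omega_\rho\cap E$. On $\Omega'$ we have $w(u_1)\le(1+C/\sqrt k)\,w(-u_1)$, and hence $\varphi'(u_1)\le k+CL/u_1$. With $u_2=u_1/L$ it follows that
$$
V(x_{u_2})-V(x)\le ku_2+C\le k\log(1+u_2)+C+1.
$$
Another change of variables now gives $\E[\Psi(X_{u_2});X\in\Omega']\le C\E\Psi(X)$. By \eqref{dilate}, the contribution of $\Omega'$ to \eqref{radial} is at most $C\rho L^2\sqrt k\,\E\Psi$. The complement contributes at most $4+4n\nu(\Omega\setminus\Omega_\rho)$.
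\end{proof}

\subsection{Reducing the Dimension}
The lemma of this subsection says that a projection of rank $k'$ can be treated as if the dimension were $2k'$.

\begin{lemma}\label{needle}
Let $\nu$ be $(d,t)$-admissible with $t>0$, and let $\Pi$ be an orthogonal projection of rank at most $k'$. Then $\sqrt t\,\cN_\nu(\Pi x)\le\kappa(2k')\sqrt{\omega(\nu)}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{seminorm} (a) and (b), it is enough to find observations $W$ such that $\nu_W$ is $(2k',t)$-admissible with the same $c_\ell$, and $\Var(\Pi\E[X\mid W])$ is arbitrarily small.

Identify $E$ isometrically with $\R^k$. On $E$, the vector $\Pi x$ depends only on the projection of $x$ onto a subspace $F\subset\R^k$ with $\dim F\le k'$. Starting from $Y_0=0$ and $J_0=0$, solve
$$
dY_s=P_s(X\,ds+d\beta_s),\qquad dJ_s=P_s\,ds.
$$
Here $P_s$ is the orthogonal projection onto $(\Sigma_sF)^\perp$, and $\Sigma_s$ is the covariance matrix of
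$$
\nu_s(dx)\propto\exp\bigl(Y_s\cdot x-\tfrac12x^TJ_sx\bigr)\nu(dx).
$$
Since $\Sigma_s$ is positive definite, $P_s$ is a bounded smooth function of $(Y_s,J_s)$, and the solution exists for all time. By the standard filtering equations, $\nu_s$ is the law of $X$ given the path of $Y$ up to time $s$, and its barycenter satisfies $db_s=\Sigma_sP_s\,d\tilde\beta_s$. As $P_s\Sigma_s$ vanishes on $F$, the vector $\Pi b_s$ is constant.

Stop at a large time $T$. We have $0\le J_T\le TI$ and $\Tr(TI-J_T)\le k'T$. So the span $E_1$ of the eigenvectors of $J_T$ with eigenvalue below $T/2$ has dimension at most $2k'$. Write $x=(x_1,x_2)\in E_1\oplus E_1^\perp$ and take $W=(Y,X_2)$. Then $\nu_W$ is almost surely $(2k',t)$-admissible with the same $c_\ell$. It remains to show that $\E|\E[X\mid W]-b_T|^2\to0$ as $T\to\infty$.

Let $X'$ be a conditionally independent copy of $X$ given $Y$. By the Brascamp--Lieb inequality, $\E|X_2-X_2'|^2\le4k/T$. Exchanging $X_2$ and $X_2'$ does not change the Gaussian factor in the conditional density of $(X,X')$. Let $\varrho$ be the density of $\nu$. The expected total variation distance between the conditional laws of the pair before and after the exchange is
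$$
\E\Bigl(1-\frac{\varrho(X_1,X_2')\,\varrho(X_1',X_2)}{\varrho(X)\,\varrho(X')}\Bigr)_+.
$$
This tends to $0$, because $X$ and $X'$ both have law $\nu$, and $\log\varrho$ is uniformly continuous on compact subsets of the interior of its support. After the exchange, the first point $(X_1,X_2')$ has conditionally independent components. Hence the expected total variation distance between the laws of $X_1$ given $(Y,X_2)$ and given $Y$ tends to $0$. Since $\Omega$ is bounded and $\E\Var(X_2\mid Y)\to0$, the claim follows.
\end{proof}

\subsection{Poisson Observations}
In this subsection we analyze one round of the procedure that locates the facets near $X$. Fix $R$ with $10L\le R\le n$.

Let $\nu$ be $(k,t)$-admissible with barycenter $b$, where $t>0$ and $RL^2\le k\le d$. Let $0<\theta\le2n^2$ and $\cA\subset\cL$ be such that
\begin{equation}\label{active}
c_\ell\ge\theta\quad\text{and}\quad\ell(b)\ge R\qquad\text{for all }\ell\in\cA.
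\end{equation}
Put $y_\ell(x)=\theta e^{-\ell(x)}$. Given $X\sim\nu$, observe independent Poisson variables $Z=(Z_\ell)_{\ell\in\cA}$ with means $y_\ell(X)$. The law of $X$ given $Z=z$ is
$$
\nu_z(dx)\propto\exp\Bigl(-\sum_{\ell\in\cA}\bigl(z_\ell\,\ell(x)+\theta e^{-\ell(x)}\bigr)\Bigr)\nu(dx).
$$
It is $(k,t)$-admissible, with $c_\ell$ increased by $\theta$ for $\ell\in\cA$. Let $b(z)$ be its barycenter, and let $\Phi(x)=\E[b(Z)\mid X=x]$.

\begin{lemma}[One Round]\label{round}
(a) $\E\sum_{\ell\in\cA}y_\ell(X)\le4k/R$.

(b) For every $\eta\in(0,1)$,
$$
\sqrt t\,\cN_\nu(\Phi)\le2L\Bigl[\eta\,\kappa(k)+CL^{3/2}\kappa\Bigl(\frac{CLk}{R\eta^2}\Bigr)+2\Bigr]\sqrt{\omega(\nu)}.
$$
\end{lemma}

\begin{proof}
Every smooth convex $h$ satisfies $\E(X-b)\cdot\nabla h(X)\ge0$. For $\ell\in\cA$ and $h=e^{-\ell}$,
$$
(x-b)\cdot\nabla h(x)=(\ell(b)-\ell(x))e^{-\ell(x)}\ge\tfrac R2e^{-\ell(x)}-e^{-R/2}.
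$$
The function $V-\sum_{\cA}y_\ell$ is convex, so Lemma~\ref{basic} (b) gives
$$\tfrac R2\E\sum y_\ell\le k+\theta n^2e^{-R/2}\le2k.$$
This proves (a). We divide the proof of (b) into three steps.

{\it Step 1.} Let $w_\ell(z)=\sqrt t\,(b(z+e_\ell)-b(z))$ and
$$
B(x,z)=\sum_{\ell\in\cA}y_\ell(x)\,w_\ell(z)w_\ell(z)^T.
$$
Regard $\Phi$ as a function of the Poisson means. Its partial derivatives are given by $\sqrt t\,\partial_\ell\Phi=\E[w_\ell(Z)\mid X=x]$. Let $\nu_s$ be as in Lemma~\ref{seminorm} (c). Lemma~\ref{basic} (c), applied under $\nu_s$ to each $\xi\cdot\Phi$, and Jensen's inequality give
\begin{equation}\label{covPhi}
t\Cov_{\nu_s}\Phi\le\int\E[B(x,Z)\mid X=x]\,\nu_s(dx).
\end{equation}

{\it Step 2.} We show that $B=B'+B''$, where $B',B''\ge0$ and
\begin{equation}\label{split}
\|B'\|\le CL^3\quad\text{and}\quad\Tr B'\le CLk/R\quad\text{everywhere},\qquad\E\Tr B''(X,Z)\le1.
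\end{equation}
Fix $z$, write $\E_z$ for expectation under $\nu_z$, and put $p_\ell=\E_ze^{-\ell}$. Then $\nu_{z+e_\ell}$ has density $e^{-\ell}/p_\ell\le1/p_\ell$ with respect to $\nu_z$. By Jensen's inequality and Lemma~\ref{basic} (a), $\xi\cdot w_\ell\le\log(1/p_\ell)+|\xi|^2/2$ for all $\xi$. Thus
\begin{equation}\label{jump}
|w_\ell|^2\le2\log(1/p_\ell).
\end{equation}
Also $(\E_zy_\ell)w_\ell=\sqrt t\Cov_z(y_\ell,X)$. For a unit vector $\xi$, Lemma~\ref{basic} (a) and (c) therefore give
$$
\xi^T(\E_zB)\xi=\sqrt t\,\Cov_z\Bigl(\sum_\ell(\xi\cdot w_\ell)y_\ell,\ \xi\cdot X\Bigr)\le\bigl(\xi^T(\E_zB)\xi\bigr)^{1/2}.
$$
Hence $\E_zB\le I$.

Let $B_1$ be the part of the sum $B$ that comes from the $\ell$ with $p_\ell\ge n^{-5}$. By \eqref{jump}, these terms have $|w_\ell|^2\le\sigma:=10L$, while
$$\E_z\Tr(B-B_1)\le\theta n^2\cdot10Ln^{-5}\le20L/n.$$
Choose an odd $q\in[L,L+2]$. Apply Lemma~\ref{basic} (d) to $B_1$ under each $\nu_z$, and to the scalar $\sum y_\ell$ under $\nu$. In view of (a), this gives
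$$
\E\Tr B_1^{2q}\le d\,a_1^{2q},\qquad\E\Bigl(\sum y_\ell\Bigr)^{2q}\le a_2^{2q},
$$
where $a_1=2+2q^2\sigma\le CL^3$ and $a_2=8k/R+2q^2\le Ck/R$. Set $B'=0$ if $\sum y_\ell>ea_2$. Otherwise, obtain $B'$ from $B_1$ by replacing the eigenvalues above $ea_1$ with $0$. Since $\Tr B_1\le\sigma\sum y_\ell$, the first two bounds in \eqref{split} hold, and
$$
\E\Tr(B_1-B')\le(da_1+\sigma a_2)e^{1-2q}\le CL^3/n.
$$
This proves \eqref{split}.

{\it Step 3.} Substituting $B'$ and $B''$ for $B$ on the right of \eqref{covPhi} defines matrices $D_s'$ and $D_s''$. They satisfy $\|D_s'\|\le CL^3$, $\Tr D_s'\le CLk/R$ and $\E\Tr D_s''\le1$. Since $\Cov_{\nu_s}X\le I/s$, the matrix $U_s$ of Lemma~\ref{seminorm} (c) satisfies
$$U_sU_s^T\le t\Cov_{\nu_s}\Phi\le D_s'+D_s''.$$
So $U_s$ is the product of the block row $((D_s')^{1/2},(D_s'')^{1/2})$ and a contraction. That is, $U_s=U'+U''$ with $U'U'^T\le D_s'$ and $U''U''^T\le D_s''$.

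Let $\Pi$ project onto the right singular vectors of $U'$ with singular value above $\eta$. Its rank is at most $CLk/(R\eta^2)$. Write
$$U_s=U'(I-\Pi)+U'\Pi+U''.$$
We use Lemma~\ref{seminorm} (a) on each term, followed by \eqref{kappa} for the first, Lemma~\ref{needle} for the second, and Lemma~\ref{basic} (a) for the third. The result is
$$
\sqrt s\,\cN_{\nu_s}(U_sx)\le\Bigl[\eta\kappa(k)+CL^{3/2}\kappa\Bigl(\frac{CLk}{R\eta^2}\Bigr)\Bigr]\sqrt{\omega(\nu_s)}+(\Tr D_s'')^{1/2}.
$$
Now (b) follows from Lemma~\ref{seminorm} (c), since $\E\omega(\nu_s)\le\omega(\nu)$ and $\int_t^{n^2t}ds/s=2L$.
\end{proof}

\subsection{Iteration}
We now repeat the Poisson round with doubling intensities until Lemma~\ref{away} applies, and solve the resulting recursion.

\begin{lemma}\label{main}
$\kappa(d)\le L^7\exp\bigl(5\sqrt{\log d\cdot\log L}\bigr)$.
\end{lemma}

\begin{proof}
Let $10L\le R\le n$ and $RL^2\le k\le d$, and let $\nu^0=\nu$ be $(k,t)$-admissible with $t>0$. Put $\theta_h=2^hn^{-2}$, and let $h_0\le7L$ be the first index with $\theta_{h_0}\ge n^2$. Suppose that $\nu^0,\dots,\nu^h$ have been defined, with barycenters $b^0,\dots,b^h$. Let
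$$
\cA_h=\{\ell\in\cL:\ell(b^{h'})\ge R\text{ for all }h'\le h\}.
$$
If $h<h_0$, obtain $\nu^{h+1}$ from $\nu^h$ by one Poisson round with parameters $\theta_h$ and $\cA_h$. A member of $\cA_h$ has been used in all earlier rounds, so its coefficient in $\nu^h$ is at least $n^{-2}+\theta_0+\dots+\theta_{h-1}=\theta_h$. Thus \eqref{active} holds for every $h\le h_0$. Each $c_\ell$ increases by at most $2n^2$ in total, so $\E\omega(\nu^h)\le\omega(\nu)+2\le3\omega(\nu)$.

We claim that, except with probability $3/n+\nu(\partial^*)$,
\begin{equation}\label{resolved}
s_i(b^{h_0})\le6LR\,s_i(X)\qquad\text{for all }i.
\end{equation}
By Lemma~\ref{round} (a), the probability that $\ell(X)\le2$ for some $\ell\in\cA_{h_0}$ is at most $4e^2k/(Rn^2)\le1/n$. Given the first $h$ rounds, $s_i(X)/s_i(b^h)$ is non-negative and log-concave with mean $1$, and $s_i(b^{h_0})/s_i(b^h)$ is a conditional expectation of it. By \eqref{moments} and Jensen's inequality, the latter ratio exceeds $6L$ with probability at most $2n^{-3}$. The union over $i$ and $h$ has probability at most $2/n$.

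Suppose that none of these events occurs and that $X\notin\partial^*$. For each $i$ there is $\ell=2^js_i\in\cL$ with $1\le\ell(X)\le2$. Then $\ell\notin\cA_{h_0}$, so $\ell(b^h)<R\le R\ell(X)$ for some $h$. This gives \eqref{resolved}.

Lemma~\ref{away} with $\rho=6LR$ now shows that $t\,\E\cN_{\nu^{h_0}}(x)^2\le CRL^3\omega(\nu)$. Apply Lemma~\ref{seminorm} (b) and Lemma~\ref{round} (b) in each round, and add up with Minkowski's inequality. Taking the supremum over $\nu$ and $t$, we obtain
$$
\kappa(k)\le C(RL^3)^{1/2}+CL^2\Bigl[\eta\,\kappa(k)+L^{3/2}\kappa\Bigl(\frac{CLk}{R\eta^2}\Bigr)+1\Bigr].
$$
Choose $\eta=1/(2CL^2)$. Since $\kappa(k)$ is finite and $L$ is large, it follows that
$$
\kappa(k)\le L^3\sqrt R+L^4\kappa(L^6k/R).
$$
For $k<RL^2$ this is also true, because $\kappa(k)\le\sqrt k$.

Finally take $R=L^6e^\gamma$ with $\gamma=\sqrt{\log d\cdot\log L}$. Then $10L\le R\le n$. Starting from $k=d$, the argument of $\kappa$ drops below $1$ after $1+\lfloor(\log d)/\gamma\rfloor$ steps. Therefore
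$$\kappa(d)\le2L^3\sqrt R\,L^{4(\log d)/\gamma}\le L^7e^{5\gamma}.\qedhere$$
\end{proof}

\subsection{Linear Approximation: Theorem~\ref{thm4}}\label{sec:linear}
This subsection converts Lemma~\ref{main} into a bound on dimension.

Consider the functions $g$ that Lemma~\ref{smoothing} assigns to the class in (i), or in (ii). Choose $g_1,g_2,\dots$ among them, each at $L^2(\mu)$-distance more than $\delta/2$ from the span of its predecessors, for as long as this is possible. It suffices to bound the length $M$ of any such sequence, since the span of a maximal one can serve as $\cV$. Form $G$ and $\Psi$ from $g_1,\dots,g_M$.

Let $\mu_0$ be the probability measure proportional to $\exp(-n^{-2}\sum_{\cL}e^{-\ell})\mu$. Its density with respect to $\mu$ lies in $[1/e,e]$. By \eqref{layer} and Lemma~\ref{smoothing},
\begin{equation}\label{weight}
\omega(\mu_0)\le CA\sqrt d\ \text{ in case (i)},\qquad\omega(\mu_0)\le C\ \text{ in case (ii)}.
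\end{equation}
For $X\sim\mu_0$, let $\mu_t$ be the law of $X$ given $tX+\beta_t$. It is $(d,t)$-admissible. The matrix $\Gamma_t=\E_{\mu_t}GG^T$ is positive definite, with trace at most $1$. For such a matrix with eigenvalues $\gamma_a$, put $\Ent\Gamma=\sum_a\gamma_a\log(e/\gamma_a)$.

At time $0$, the choice of the $g_a$ gives $\prod_aM\gamma_a\ge(\delta^2/4e)^M$, while $\prod_a\max(M\gamma_a,1)\le e^M$. By the inequality of arithmetic and geometric means, $\sum_a\min(\gamma_a,1/M)\ge\delta^2/(4e^2)$. As $u\log(e/u)$ increases on $[0,1]$, we get
\begin{equation}\label{start}
\Ent\Gamma_0\ge\tfrac1{30}\delta^2\log M.
\end{equation}
At time $T=n^4$ we have $\Var_{\mu_T}G\le n^{-2}$. So the eigenvalues of $\Gamma_T$ other than the largest add up to at most $n^{-2}$, and by concavity
\begin{equation}\label{end}
\Ent\Gamma_T\le2+n^{-2}\log M.
\end{equation}

In between, $d\Gamma_t=\sum_jD_j\,d\tilde\beta_{t,j}$ with $D_j=\Cov_{\mu_t}(X_j,GG^T)$. The function $\Ent$ is bounded and concave, and It\^o's formula gives
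\begin{equation}\label{ito}
\Ent\Gamma_0=\E\Ent\Gamma_T+\frac12\int_0^T\E I_t\,dt,\qquad I_t=\sum_{j,a,c}(D_j)_{ac}^2\,\frac{\log\gamma_a-\log\gamma_c}{\gamma_a-\gamma_c}.
\end{equation}
Here coordinates are taken in an eigenbasis of $\Gamma_t$, and the quotient is $1/\gamma_a$ when $\gamma_a=\gamma_c$. In this basis $\E_{\mu_t}|OG|^2=\frac12\sum_{a,c}O_{ac}^2(\gamma_a+\gamma_c)$ for symmetric $O$. Hence
$$
\cN_{\mu_t}(x)^2=\sum_{j,a,c}\frac{2(D_j)_{ac}^2}{\gamma_a+\gamma_c}.
$$
The functions $G_a/\sqrt{\gamma_a}$ are orthonormal in $L^2(\mu_t)$. Bessel's inequality for $G_c(X_j-\E_{\mu_t}X_j)$, summed over $c$ and $j$, gives $\sum_{j,a,c}(D_j)_{ac}^2/\gamma_a\le\Var_{\mu_t}X$. Next, for $u\ge v>0$,
$$
\frac{\log u-\log v}{u-v}\le\frac{2+2L}{u+v}+\frac1n\Bigl(\frac1u+\frac1v\Bigr).
$$
Indeed, the left side is at most $(2+\log(u/v))/(u+v)$, which suffices when $u/v\le n^2$. It is also at most $(uv)^{-1/2}$, which suffices otherwise. Consequently
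$$
I_t\le(1+L)\,\cN_{\mu_t}(x)^2+\tfrac2n\Var_{\mu_t}X.
$$
For $t\le1$ this is at most $CL$, because $\Var_{\mu_t}X\le1$. For $t\ge1$, its expectation is at most $((1+L)\kappa(d)^2\omega(\mu_0)+2)/t$ by \eqref{kappa}. Since $n^{-2}\le\delta^2/60$, we conclude from \eqref{start}--\eqref{ito} that
$$
\delta^2\log M\le CL^2(1+\kappa(d)^2)\,\omega(\mu_0).
$$
We have $L\le C\log(3m/\delta)$, so Lemma~\ref{main} bounds the right side by $K(\delta)^C\omega(\mu_0)$. Together with \eqref{weight}, this proves Theorem~\ref{thm4}. \qed

\subsection{From Sets to Functions}
To pass between $\cS(\Omega)$ and $\cC_r(\Omega)$ we represent a convex set as the zero set of a well-scaled convex function. The lemma holds for every convex body $\Omega$.

\begin{lemma}\label{sets}
Let $S$ be the intersection of $\Omega$ with finitely many closed half-spaces. There is a convex $f\ge0$ that vanishes on $S$, has $\|f\|_r\le r$ for all $1\le r<\infty$, and satisfies $\mu\{x\notin S:f(x)\le\eta\}\le6\eta$ for all $\eta>0$.
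\end{lemma}

\begin{proof}
Assume $S\ne\Omega$, and write $S=\{x\in\Omega:l_j(x)\le0\text{ for all }j\}$. We take the affine functions $l_j$ to be non-constant, to define distinct half-spaces, and to satisfy $\mu(l_j>0)>0$. For $a_j\ge0$ let $f_a=\max_ja_j(l_j)_+$, and consider
$$
\int_{\Omega\setminus S}(f_a-\log f_a)\,d\mu.
$$
This function of $a$ is finite when all $a_j=1$, is lower semicontinuous by Fatou's lemma, and tends to infinity with $|a|$. Let $f=f_a$ be a minimizer. Up to null sets, the convex cells $\Omega_j=\{x\in\Omega:f=a_jl_j>0\}$ partition $\Omega\setminus S$. Differentiation with respect to $\log a_j$ gives $\int_{\Omega_j}(f-1)\,d\mu=0$.

Thus on each cell of positive measure, $f$ is a non-negative random variable with mean $1$ and a log-concave density $\varrho$. The moment bound follows from \eqref{moments}. By Fradelizi's inequality \cite{Fra}, a log-concave density on the line is at least $1/e$ times its maximum at its mean. So for $u\le\frac12$ we have $\varrho\ge\varrho(u)/e$ on $[u,1]$, whence $\varrho(u)\le2e<6$. This gives the last claim.
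\end{proof}

\subsection{Upper Bounds: Theorem~\ref{thm1} (ii) and Theorem~\ref{thm3}}\label{sec:upper}
We deduce the entropy bounds from Theorem~\ref{thm4} and the fact that the unit ball of $\cV$ has a $\delta$-net of cardinality at most $(3/\delta)^{\dim\cV}$.

For convex sets, take $\eta=\delta^2/6$ in Lemma~\ref{sets}. Then $1-\min(f/\eta,1)$ is within $\delta$ of $1_S$ in $L^2(\mu)$. Apply Theorem~\ref{thm4} (i) with $A=1/\eta$, and add the constants to $\cV$. Polyhedral sets are dense in $\cS(\Omega)$, so
\begin{equation}\label{setwidth}
\text{all of $\cS(\Omega)$ is within $2\delta$ of $\cV$},\qquad\log\dim\cV\le K(\delta)^C\delta^{-4}\sqrt d.
\end{equation}
This yields a $3\delta$-net for $\cS(\Omega)$ in $L^2(\mu)$. Since $\|1_S-1_{\{h>1/2\}}\|_1\le4\|1_S-h\|_2^2$ for any $h$, the choice $\delta=\sqrt\eps/6$ gives the first bound in Theorem~\ref{thm1} (ii).

For $f\in\cC_r(\Omega)$, truncation at $\pm T$ with $T=(2/\eps)^{p/(r-p)}$ changes $f$ by at most $\eps/2$ in $L^p$. The truncated function is $2T\min(\tilde f,1)-T$, where $\tilde f=(f+T)_+/(2T)$ is convex and $\|\tilde f\|_1\le1$. Theorem~\ref{thm4} (i) with $A=1$ provides a $2\delta$-net in $L^2(\mu)$ for the functions $\min(\tilde f,1)$, and we may truncate its members to $[0,1]$. For $|h|\le1$ we have $\|h\|_p\le\|h\|_2^{\min(1,2/p)}$. The choice $2\delta=(\eps/4T)^{\max(1,p/2)}$ gives the second bound in Theorem~\ref{thm1} (ii).

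The same argument with $T=1$ and Theorem~\ref{thm4} (ii) proves Theorem~\ref{thm3}. \qed

\subsection{Lower Bounds: Theorem~\ref{thm1} (i) and Theorem~\ref{thm2}}
Both lower bounds come from cutting $\Omega$ with random half-spaces, as in \cite{Naz,KOS}.

\begin{lemma}\label{lower}
There is an absolute constant $c_0>0$ with the following property. Let $\Omega$ be a convex body and $u\ge6$. Suppose that the shell $D=\{1\le|x|\le1+u^{-2}\}$ has $\mu(D)\ge\frac12$, and that $\mu\{x:x\cdot v>\frac12\}\le\zeta$ for every unit vector $v$. Then there is a random set $S$, the intersection of $\Omega$ with finitely many closed half-spaces, such that for every $h\in L^1(\mu)$,
$$
\mathbb P\bigl(\|1_S-h\|_1\le c_0\bigr)\le\exp\Bigl(-\frac{c_0}{\zeta+e^{-u^2/9}}\Bigr).
$$
\end{lemma}

\begin{proof}
Let $\pi(u)$ be the upper tail of the standard normal law. Take $M=\lfloor1/\pi(u)\rfloor$ independent standard Gaussian vectors $\xi_j$, and let $H_j=\{x:\xi_j\cdot x>u\}$. Let $D_j$ be the set of points of $D$ that lie in $H_j$ and in no other $H_i$, and put $a_j=\mu(D_j)$.

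For $x\in D$ we have $u-1/u\le u/|x|\le u$, so $\pi(u)\le\mathbb P(x\in H_j)\le\min(C\pi(u),\frac12)$. It follows that $\E\sum a_j\ge c_1$ for an absolute $c_1>0$. If $x,x'\in D$ make an angle of at least $60^\circ$, then $|x+x'|\le1.8$, and
$$
\mathbb P(x,x'\in H_j)\le\pi(u+u/9)\le e^{-u^2/9}\pi(u).
$$
The remaining pairs in $D\times D$ have measure at most $\zeta$. Hence $\E\sum a_j^2\le\zeta+e^{-u^2/9}$. Since $\sum a_j\le1$, we can fix the half-spaces so that
$$
\sum a_j\ge c_1/2,\qquad\sum a_j^2\le(4/c_1)(\zeta+e^{-u^2/9}).
$$

Form $S$ by removing each $H_j$ from $\Omega$ independently with probability $\frac12$. We may assume that $0\le h\le1$. The variables $\int_{D_j}|1_S-h|\,d\mu$ are independent, lie in $[0,a_j]$, and have means $a_j/2$. By Hoeffding's inequality, their sum is at most $c_1/8$ with probability at most $\exp(-2(c_1/8)^2/\sum a_j^2)$.
\end{proof}

Under the hypotheses of the lemma, $H(c_0,\cS(\Omega),\|\cdot\|_1)\ge c_0/(\zeta+e^{-u^2/9})$. To obtain the same bound for $\cC_r(\Omega)$, let $f$ correspond to $S$ as in Lemma~\ref{sets}. Then $f/r\in\cC_r(\Omega)$, and $\|f/r-h\|_p\le\eps$ implies
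$$
\bigl\|1_S-\bigl(1-\min(rh/\eta,1)\bigr)\bigr\|_1\le6\eta+r\eps/\eta.
$$
The right side is at most $c_0$ when $\eta=c_0/12$ and $\eps\le c_0^2/(24r)$.

It remains to verify the hypotheses for large $d$. Put a general $\Omega$ in isotropic position, and let $X\sim\mu$. The thin-shell theorem of Klartag and Lehec \cite{KL} (see also \cite{CK}) states that $\Var|X|^2\le Cd$. So $\bigl||X|-\sqrt d\bigr|\le C_1$ with probability at least $\frac12$, for an absolute $C_1$. Dilate $\Omega$ by $1/(\sqrt d-C_1)$ and take $u^2=(\sqrt d-C_1)/(2C_1)$. Log-concave marginals have exponential tails, so we may take $\zeta=e^{-c\sqrt d}$. This proves Theorem~\ref{thm1} (i).

For the ball $(1+1/d)\B$, take $u^2=d$. Then $\mu(D)=1-(1+1/d)^{-d}\ge\frac12$, and the usual bound on the volume of a cap allows $\zeta=e^{-d/32}$. This proves Theorem~\ref{thm2}. \qed

\subsection{Sample Sizes: Corollary~\ref{cor}}
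Finally, we turn the approximating subspaces into estimators.

Let $(X_i,Y_i)$, $i\le N$, be the data, with $\E[Y_i\mid X_i]=f(X_i)$ and $\E[Y_i^2\mid X_i]\le2$. For an orthonormal basis $(v_a)$ of $\cV$, the estimator $\hat f=\sum_a\bigl(N^{-1}\sum_iY_iv_a(X_i)\bigr)v_a$ satisfies
$$
\E\|\hat f-f\|_2^2\le\operatorname{dist}(f,\cV)^2+2\dim\cV/N.
$$
Theorem~\ref{thm4} (ii), applied to $(f+1)/2$ with the constants added to $\cV$, gives part (ii). The upper bound in part (i) follows from \eqref{setwidth} with $\hat S=\{\hat f>\frac12\}$.

For the lower bound, let $S$ be the random set of Lemma~\ref{lower}. Once the design points and any internal randomness are fixed, an estimator has at most $2^N$ possible outputs. Its error is therefore at most $c_0$ with probability at most $2^N\exp(-e^{c\sqrt d})$. So an expected error below $c_0/2$ requires $N\ge e^{c\sqrt d}-1$. \qed

\end{document}
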